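\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\newcommand{\finprf}{\unskip\null\hfill$\square$\vskip 0.3cm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{\sl Uniqueness and spherical symmetry of the $\,3D\,$ Skyrmion of degree one in the near-BPS regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Skyrme energy of maps from $\R^3$ to $S^3$, with a sextic term of coefficient $\lambda$ and a pion mass $m$. We prove that if $\lambda\ge\lambda_0>1$ and $\lambda m^4$ is large, then the minimizer of degree one is unique up to rigid motions and is a spherically symmetric hedgehog. The competitors are all maps of finite energy and degree one, with no assumption of symmetry or regularity. The proof combines the isoperimetric inequality with a nonlinear Korn inequality on the level sets of the competitor, and it gives a quantitative stability estimate. The case $\lambda=m=0$ remains open.
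\end{abstract}

\section{Introduction}

In Skyrme's model \cite{Sk} the nucleon is a map from $\R^3$ to $S^3$ with least energy among the maps of degree one. Its existence was proved by Esteban \cite{E1,E2} and by Lin and Yang \cite{LY}. These proofs work by compactness, and they do not tell what the minimizer is. Since Skyrme it has been taken to be a {\it hedgehog}, that is, a map which commutes with rotations. The problem restricted to hedgehogs is well understood \cite{KL,MT,Je}. But it is not known that the unrestricted minimizer is a hedgehog, nor that it is unique or smooth. Arguments for its symmetry, based on pointwise minimization and rearrangement, are described in \cite{MRS}; that a rigorous proof is missing is pointed out in \cite{MSS}.

Here these three questions are answered for the Skyrme energy completed by its two usual additional terms, the pion mass \cite{AN} and the sextic term \cite{Ja}, when these terms dominate. This is the near-BPS regime, proposed by Adam, S\'anchez-Guill\'en and Wereszczy\'nski \cite{ASW} to account for the small binding energies of nuclei (see also \cite{GHS}). To my knowledge this is the first proof of the symmetry of the minimizer for a Skyrme energy on $\R^3$ which contains the Dirichlet term.

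The result is not inherited from the limiting BPS model. That model is invariant under all volume preserving diffeomorphisms, so most of its minimizers have no symmetry. Moreover its hedgehog has compact support and infinite Dirichlet energy. Speight \cite{Sp} showed that hedgehogs of finite Dirichlet energy are critical for that energy under volume preserving deformations, and left open their stability under such deformations.

In dimension two, the symmetry of chiral magnetic skyrmions has recently been proved by Di Fratta, Muratov, Simon and Slastikov \cite{DMSS} and by Li \cite{Li} (see also \cite{Du}). They bound the energy density from below by a null Lagrangian, which is built from the radial solution and contains a weighted degree. Our first step is of the same kind, but the lower bound also contains the areas of the level sets of the competitor. These are estimated by the isoperimetric inequality, an idea used for radial deformations in elasticity by Sivaloganathan and Spector \cite{SS}.

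This lower bound holds in the core of the Skyrmion and fails in its tail. There the energy is essentially quadratic in the gradient, whereas in dimension three the degree is cubic. The main new ingredient deals with the tail. The geometric rigidity theorem of Friesecke, James and M\"uller \cite{FJM} selects a rotation near the centre. A linearized form of the degree, which is only quadratic, then carries this rigidity outwards from one level set to the next. It follows that whatever a competitor gains in the tail is a small fraction of what it loses elsewhere.

The method needs both the sextic term and a tail which is thin compared with the core. It does not settle the question for the functional of \cite{E1,E2}, which has neither. Also, the threshold in the theorem is not computed, so no claim is made about particular fitted values of the constants.

\section{Main theorem and auxiliary results}

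Let $P=(0,0,0,1)$. For $\phi\in H^1_{loc}(\R^3,S^3)$ put
$$|A(\phi)|^2=\sum_{i<j}|\partial_i\phi\wedge\partial_j\phi|^2,\qquad J(\phi)=\det(\phi,\partial_1\phi,\partial_2\phi,\partial_3\phi),$$
and, for $\lambda,m>0$,
$$\mathcal E(\phi)=\int_{\R^3}|\nabla\phi|^2+|A(\phi)|^2+\lambda\,J(\phi)^2+m^2|\phi-P|^2\,dx .$$
Let $X$ be the set of maps with $\mathcal E(\phi)<\infty$. The degree of $\phi\in X$ is the integer $d(\phi)=\frac1{2\pi^2}\int J(\phi)\,dx$ (see \cite{EM}), and $I_k$ is the infimum of $\mathcal E$ over the maps of degree $k$. The hedgehog with profile $f$ is
$$\phi_f(x)=\Big(\sin f(|x|)\,\frac x{|x|},\ \cos f(|x|)\Big).$$

\begin{theorem}\label{T1}
For every $\lambda_0>1$ there is $M>0$ with the following property. If $\lambda\ge\lambda_0$ and $\lambda m^4\ge M$, then $I_{\pm1}$ is achieved, and there is a strictly decreasing profile $f$, with $f(0)=\pi$ and $f(\infty)=0$, such that the minimizers of degree $\pm1$ are exactly the maps
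$$x\mapsto\phi_f\big(O(x-x_0)\big),\qquad x_0\in\R^3,\quad O\in O(3),\quad \det O=\pm1 .$$
\end{theorem}

Thus the theorem applies to every $m>0$ if $\lambda$ is large, and to every $\lambda>1$ if $m$ is large.

Taking $(\lambda/m^2)^{1/6}$ as unit of length and $m\sqrt\lambda$ as unit of energy turns $\mathcal E$ into
\begin{equation}\label{E}
E(\phi)=\int_{\R^3}\eps^2|\nabla\phi|^2+\kappa\eps|A(\phi)|^2+J(\phi)^2+|\phi-P|^2\,dx ,
\end{equation}
with $\eps=(\lambda m^4)^{-1/6}$ and $\kappa=\lambda^{-1/2}$. We work with $E$ from now on, for $0\le\kappa\le\lambda_0^{-1/2}$ and $\eps$ small. The choice $\kappa=\eps$ gives the BPS energy plus a small multiple of Skyrme's original energy. Positive constants $c,C$ depend at most on $\lambda_0$, and $u\asymp v$ means $cv\le u\le Cv$.

Set
$$V(t)=2(1-\cos t),\quad \Lambda(b)=\eps^2+2\kappa\eps b^2+b^4,\quad \Gamma(b)=2\eps^2b^2+\kappa\eps b^4 .$$
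The minimizing profile, in the new units, is the function $h$ of the next statement. Equation (\ref{EL}) is the radial balance of forces, $p$ being the radial pressure and $\tau$ the shear stress.

\begin{proposition}\label{profile}
For $\eps$ small there is $h\in C^1([0,\infty))$, with $h(0)=\pi$, $h'<0$ and $h(\infty)=0$, such that the functions
$$a=-h',\quad b=\frac{\sin h}r,\quad \tau=2(a^2-b^2)(\eps^2+\kappa\eps b^2),\quad p(r)=\int_r^\infty\frac{2\tau(s)}s\,ds$$
satisfy
\begin{equation}\label{EL}
a^2\Lambda(b)-\Gamma(b)=V(h)+p ,
\end{equation}
\begin{equation}\label{all}
b\le a,\qquad b\le Ch,\qquad a\asymp\frac h{\eps+h^2},\qquad 0\le p\le C\eps h^2 .
\end{equation}
Define $r_*$ by $h(r_*)=\sqrt\eps$. Then $r_*\asymp1$, and
\begin{equation}\label{core}
b\asymp h,\qquad a\asymp 1/h,\qquad \tau\ge c\,\eps^2r^2\qquad\mbox{for } r\le r_* ,
\end{equation}
\begin{equation}\label{tail}
\eps a\asymp h,\quad \tau\asymp h^2,\quad \int_r^\infty b(s)^2s^2\,ds\le C\eps\,r^2b(r)^2\qquad\mbox{for } r\ge r_* .
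\end{equation}
\end{proposition}

In particular $h$ and $h'$ decay exponentially. The map $\phi_h$ is a $C^1$ diffeomorphism of $\R^3$ onto $S^3\setminus\{P\}$, with principal stretches $a,b,b$ and $J(\phi_h)=ab^2$. It belongs to $X$ and has degree one. Theorem \ref{T1} will be deduced from the following estimate: for all $\phi\in X$ of degree one, with $y=\phi_h^{-1}\circ\phi$,
\begin{equation}\label{stab}
E(\phi)-E(\phi_h)\ \ge\ c\,\eps^3\min_{O\in SO(3)}\int_{\{\phi\ne P\}}b(|y|)^2\,|\nabla y-O|^2\,dx .
\end{equation}

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{T1}, every minimizer of degree $\pm1$ is a real analytic diffeomorphism of $\R^3$ onto $S^3\setminus\{P\}$. Moreover $I_{\pm1}$ does not change if $X$ is replaced by the set of smooth maps which equal $P$ outside a ball.
\end{corollary}

Besides the coarea formula and the isoperimetric inequality, two known results are used in the proof of the theorem. The first is the weighted degree formula of \cite{EM}: for $\phi\in X$ and any bounded Borel function $\eta$ on $S^3$,
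\begin{equation}\label{deg0}
\int_{\R^3}\eta(\phi)\,J(\phi)\,dx=d(\phi)\int_{S^3}\eta .
\end{equation}
(If $\eta$ is smooth with mean zero, write $\eta\,{\rm vol}=d\sigma$. The forms $d\phi_i\wedge d\phi_j$ are closed and lie in $L^1\cap L^2$, so $\phi^*d\sigma=d\phi^*\sigma$ has integral zero. The general case follows, since both sides of (\ref{deg0}) are finite measures acting on $\eta$.)

The second is the rigidity theorem of \cite{FJM}: for every ball $B\subset\R^3$ and every $Y\in H^1(B,\R^3)$ there is $O\in SO(3)$ such that
\begin{equation}\label{FJM}
\int_B|\nabla Y-O|^2\,dx\le C\int_B\dist^2(\nabla Y,SO(3))\,dx .
\end{equation}

\section{Proof of the main results}

\noindent{\bf Proof of Proposition \ref{profile}.}
We construct the inverse function $r(t)$ of $h$, by a fixed point argument for $W=V+p+\Gamma$. Let $\mathcal K$ be the set of Lipschitz functions $W$ on $[0,\pi]$ with
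$$W(0)=0,\qquad \tfrac32\sin t\le W'(t)\le\tfrac52\sin t .$$
It is convex and compact in $C([0,\pi])$, and $W\asymp t^2$ for $W\in\mathcal K$. Given $W\in\mathcal K$, consider
\begin{equation}\label{ode}
-r'(t)=\Big(\frac{\Lambda(\sin t/r)}{W(t)}\Big)^{1/2},\qquad r>0\ \mbox{ on }(0,\pi),\qquad r(\pi)=0 .
\end{equation}
The equation for $r^3$ has a continuous and sublinear right hand side for $0<t\le\pi$, so a solution exists. It is unique, because the right hand side of (\ref{ode}) decreases with $r$. Put $a=-1/r'$, $b=\sin t/r$ and $\theta=b/a$, and define $\tau$ as in the statement. For the moment these are functions of $t$.

Since $\max(\eps,b^2)\le\sqrt{\Lambda(b)}\le\eps+b^2$, we have $r(0^+)=\infty$ and
$$\underline r\le r\le\underline r+\eps\int_t^\pi W^{-1/2},\qquad\mbox{where}\quad \underline r^3=3\int_t^\pi\frac{\sin^2 s}{\sqrt{W(s)}}\,ds\asymp(\pi-t)^3 .$$
Hence $r\ge c(\pi-t)$ and $b\le Ct$ for all $t$, while $r\asymp\pi-t$ and $b\asymp t$ for $t\ge\sqrt\eps$. It follows that $a\asymp t/(\eps+t^2)$, and that $\theta\asymp1$ on $[\pi/2,\pi)$.

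Differentiation gives $\sin t\,(\log b)'=\theta+\cos t$ and, almost everywhere,
$$\sin t\,(\log\theta)'=(1+\gamma)(\theta+\cos t)-\nu ,$$
where
$$\gamma=\frac{b\Lambda'(b)}{2\Lambda(b)}\ge0,\qquad 0\le\nu=\frac{W'\sin t}{2W}\le\frac56(1+\cos t).$$
If $\theta+\cos t$ were negative at some point, it would decrease from there on, and $\log\theta$ would tend to $-\infty$ at $t=\pi$. So $\theta+\cos t\ge0$. Using $\theta-1\ge\log\theta$, we then get $\sin t\,(\log\theta)'\ge\log\theta+\frac16(1+\cos t)$, that is,
$$\big(\cot(t/2)\,\log\theta\big)'\ge\tfrac16\cot^2(t/2).$$
Integration over $(t,\pi)$ gives $-\log\theta\ge\frac13(1-z\cot z)\ge z^2/9$, with $z=(\pi-t)/2$. Therefore
\begin{equation}\label{theta}
c\,(\pi-t)^2\le1-\theta\le1+\cos t,\qquad 0\le\theta+\cos t\le1+\cos t .
\end{equation}
As $\sin t\asymp t(\pi-t)$, these bounds imply
$$0\le\frac{\tau}{ar}=\frac{2a(1-\theta^2)(\eps^2+\kappa\eps b^2)}r\le C\eps\sin t,\qquad 0\le\frac d{dt}\Gamma(b)\le C\eps\sin t .$$
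Thus, for $\eps$ small, the function
$$\widetilde W(t)=V(t)+\int_0^t\frac{2\tau}{ar}\,ds+\Gamma(b(t))$$
belongs to $\mathcal K$. The map $W\mapsto\widetilde W$ is continuous, by Ascoli's theorem, uniqueness in (\ref{ode}) and dominated convergence. By Schauder's theorem it has a fixed point.

Let $h$ be the inverse of the corresponding function $r$. Then $W=a^2\Lambda(b)$ is (\ref{EL}). The function $b$ is monotone and bounded, and $\theta\to1$ as $t\to\pi$. So $a$ and $b$ have the same positive limit at $r=0$, and $h\in C^1([0,\infty))$. The pointwise bounds in (\ref{all})--(\ref{tail}) follow from those above and from (\ref{theta}). Finally, for $r\ge r_*$,
$$\int_r^\infty b^2s^2\,ds=\int_0^{h(r)}\frac{\sin^2t}{a}\,dt\le C\eps\,h(r)^2\le C\eps\, r^2b(r)^2 .$$
\finprf

From now on we fix $\phi\in X$ with $d(\phi)=1$. On the set $\Omega=\{\phi\ne P\}$ define
$$y=\phi_h^{-1}\circ\phi,\quad \varrho=|y|,\quad n=y/\varrho,\quad \Pi=n\otimes n,\quad F=\nabla y=(\partial_jy_i),$$
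where $F$ is given by the chain rule. On $\{y=0\}$, where $F=0$ a.e., $n$ is any fixed unit vector. Put
$$\alpha=|\nabla\varrho|=|\Pi F|,\qquad \beta=|(I-\Pi)F|,\qquad D=\det F .$$
Integrals in $dx$ are over $\Omega$ unless another set is indicated, and in them functions of $r$ are evaluated at $r=\varrho(x)$. Integrals in $dr$ are over $(0,\infty)$.

The sets $\Omega_r=\{\varrho<r\}$ have finite measure, and $F,D\in L^2(\Omega_r)$. A compactly supported Lipschitz function of $y$, extended by zero outside $\Omega$, belongs to $H^1\cap W^{1,1}(\R^3)$. If $\zeta$ is a bounded Borel function with compact support in $[0,\infty)$, then (\ref{deg0}) and the coarea formula give
\begin{equation}\label{deg}
\int\zeta D\,dx=\int4\pi r^2\zeta\,dr,\qquad \int\zeta\alpha\,dx=\int\zeta\,\Per(\Omega_r)\,dr .
\end{equation}
Write $|\Omega_r|=\frac{4\pi}3R(r)^3$ and
\begin{align*}
\iota(r)&=\Per(\Omega_r)-4\pi R^2\ge0,\\
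\chi(r)&=\frac{2|\Omega_r|}r+\frac{4\pi}3r^2-4\pi R^2=\frac{4\pi}{3r}(R-r)^2(2R+r)\ge0 .
\end{align*}
The first inequality is the isoperimetric inequality. By (\ref{deg}), $\int_{\Omega_r}D\,dx=|B_r|$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{vol}
q(r):=\big|\,|\Omega_r|^{1/2}-|B_r|^{1/2}\big|\le\|D-1\|_{L^2(\Omega_r)} .
\end{equation}
Finally, we introduce three quantities which vanish when $F\in SO(3)$:
\begin{align*}
S&=\eps^2a^2(\alpha-1)^2+a^2b^4(D-1)^2,\\
T&=\beta^2-2D+2(\alpha-1),\\
Q&=|T|+(\alpha-1)^2+(D-1)^2 .
\end{align*}

The proof of Theorem \ref{T1} rests on three propositions. The first is pointwise.

\begin{proposition}\label{pointwise}
Let $w$ be the integrand in (\ref{E}), and let
$\mu=2a^2b^2(\kappa\eps+b^2)+2b^2(\eps^2+\kappa\eps b^2)$. Almost everywhere in $\Omega$,
\begin{equation}\label{cal}
w\ge(1-\kappa)S+\eps^2b^2\,T+\tau\alpha+\mu D-p ,
\end{equation}
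with equality if $F=I$. Moreover,
\begin{equation}\label{TQ}
T\ge-2|\alpha-1|\,|D-1|,\qquad \dist^2(F,SO(3))\le CQ .
\end{equation}
\end{proposition}

\noindent{\bf Proof.}
Choose positively oriented orthonormal bases of the target and of the source of $F$, with first vectors $n$ and $\nabla\varrho/\alpha$ (any unit vector if $\alpha=0$). In these bases
$$F=\begin{pmatrix}\alpha&0\\ \xi&F'\end{pmatrix},\qquad \beta^2=|\xi|^2+|F'|^2,\qquad D=\alpha j,\quad j=\det F',$$
and $\nabla\phi$ is represented by ${\rm diag}(a,b,b)\,F$. Let $j_+=\max(j,0)$ and
$$e=j_+-D+\alpha-1,\qquad z=(\alpha-1)(D-1).$$
We claim that $e\ge-z_+$. If $j\ge0$, then $e=j(\alpha-1)^2-z$. If $j<0$, then $D\le0$ and $e\ge\alpha-1$, which is nonnegative for $\alpha\ge1$ and at least $-z$ for $\alpha<1$. This proves the claim. Since $T=(\beta^2-2j_+)+2e$ and $|F'|^2\ge2|j|$, the first inequality in (\ref{TQ}) follows.

We have $J(\phi)=ab^2D$ and $|\phi-P|^2=V(h)$, while
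\begin{align*}
|\nabla\phi|^2&=a^2\alpha^2+b^2(T+2D-2\alpha+2),\\
|A(\phi)|^2&\ge a^2b^2\alpha^2|F'|^2+b^4j^2\ge2a^2b^2\alpha D+b^4(2e+2D-2\alpha+1).
\end{align*}
The last step uses $j^2\ge2j_+-1$. Expand the quadratic form
$$\eps^2a^2\alpha^2+2\kappa\eps a^2b^2\alpha D+a^2b^4D^2$$
at $(\alpha,D)=(1,1)$ and use (\ref{EL}). This yields
$$w\ge S+2\kappa\eps b^2(a^2z+b^2e)+\eps^2b^2T+\tau\alpha+\mu D-p ,$$
with equality if $F=I$. As $b\le a$, we have $a^2z+b^2e\ge-a^2|z|$. Also $2\eps a^2b^2|z|\le S$. This proves (\ref{cal}).

If $Q\ge1/4$, then $|F|^2=(\alpha-1)^2+T+2D+1\le CQ$. If $Q<1/4$, then $\alpha,D\in(\frac12,\frac32)$, so $j>0$ and $|j-1|\le C\sqrt Q$. The singular values $t_1,t_2$ of $F'$ then satisfy $t_1t_2=j$ and $|\xi|^2+(t_1-t_2)^2=T-2e\le Q$. In both cases the second inequality in (\ref{TQ}) holds.\finprf

In the core $\Omega_{r_*}$, the negative part of $\eps^2b^2T$ is much smaller than $S$. This is false far out in the tail, and the next two propositions make up for it. Put
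$$\delta=\int_{\Omega_{r_*}}Q\,dx .$$
The sets $\Omega_r$ have no regularity and need not be connected, so (\ref{FJM}) cannot be applied to them directly.

\begin{proposition}\label{centre}
There is a radius $r_1\in(0,r_*)$, independent of $\phi$ and with $r_1\asymp1$, such that for some $O\in SO(3)$,
$$\int_{\Omega_{r_1}}|F-O|^2\,dx\le C\delta .$$
\end{proposition}

\noindent{\bf Proof.}
Dilating $x$ and $y$ by the same factor, we may assume that $r_*=2$. By (\ref{vol}) and (\ref{TQ}), $\int_{\Omega_2}|F-I|^2\le C(1+\delta)$. So we may also assume that $\delta$ is smaller than any given absolute constant. Below, $o(1)$ denotes a quantity which tends to $0$ with $\delta$, uniformly in $\phi$.

Let $u=\min(\varrho,1)$, with $u=1$ outside $\Omega$. Then $|\nabla u|\le1+\sqrt Q\,\un_{\Omega_2}$. Let $\mathcal G$ be the set of Lebesgue points of $u$ at which the Hardy--Littlewood maximal function of $\sqrt Q\,\un_{\Omega_2}$ is at most $1$. The maximal inequality gives $|\R^3\setminus\mathcal G|\le C\delta$. By the usual pointwise estimate for Sobolev functions, $u$ is $K$-Lipschitz on $\mathcal G$, with an absolute constant $K\ge1$. Set
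$$l=\frac1{4K},\qquad r_1=\frac l{K+5}.$$
By (\ref{vol}) there is a point $x_0\in\mathcal G\cap\Omega_{r_1}$. Let $B=B(x_0,2l)$ and $B'=B(x_0,l)$. Then $\varrho<1$ on $B\cap\mathcal G$.

Fix $\Theta\in C_c^\infty(B_2,\R^3)$ equal to the identity on $B_1$, and let $Y=\Theta(y)$. Then $Y=y$ and $\nabla Y=F$ on $\Omega_1$, while $|\nabla Y|^2\le C(1+Q\un_{\Omega_2})$ a.e. Hence $\int_B\dist^2(\nabla Y,SO(3))\le C\delta$. By (\ref{FJM}) and Poincar\'e's inequality there are $O\in SO(3)$ and $x_1\in\R^3$ such that
\begin{equation}\label{rig}
\int_B|\nabla Y-O|^2+|Y-O(x-x_1)|^2\,dx\le C\delta .
\end{equation}

We claim that $\Omega_{r_1}\cap\mathcal G\subset B$. For $\delta$ small, some $x\in B(x_0,r_1)\cap\mathcal G$ satisfies $|Y(x)-O(x-x_1)|\le r_1$. At this point $|Y(x)|\le(K+1)r_1$, so $|x_1-x_0|\le(K+3)r_1$ and $B(x_1,2r_1)\subset B'$. By (\ref{rig}), $|\Omega_{2r_1}\cap B'|\ge|B_{2r_1}|-o(1)$. With (\ref{vol}) this gives
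$$|\Omega_{2r_1}\setminus B'|=o(1).$$
If there were a point $x'\in(\Omega_{r_1}\cap\mathcal G)\setminus B$, then $\Omega_{2r_1}\setminus B'$ would contain $B(x',r_1/K)\cap\mathcal G$, whose measure is at least $c-C\delta$. This is impossible for $\delta$ small, and the claim follows.

Thus $|\Omega_{r_1}\setminus B|\le C\delta$. On this set we use $|F-O|^2\le C(1+Q)$, and on $\Omega_{r_1}\cap B$ we use (\ref{rig}).\finprf

For a weight $\omega\ge0$ define
$$\widehat\omega(r)=\frac1{(1+r)^3}\int_r^\infty\omega(s)\,s^2\,ds .$$
The next proposition is the Korn inequality which carries the rigidity outwards. It is essential that $T$ appears in it without absolute value.

\begin{proposition}\label{korn}
Let $r_1$ and $O$ be as in Proposition \ref{centre}. For every bounded Borel function $\omega\ge0$ with compact support in $[r_1,\infty)$,
\begin{align*}
\int\omega\,|F-O|^2\,dx\le2\int\omega\,T\,dx&+C\int\omega\,(\alpha-1)^2\,dx+C\int\omega\,\iota\,dr\\
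&+C\int\widehat\omega\,|F-O|^2\,dx+C\,\widehat\omega(0)\,\delta .
\end{align*}
\end{proposition}

\noindent{\bf Proof.}
Replacing $\phi(x)$ by $\phi(O^{-1}x)$, we may assume that $O=I$. Put $G=F-I$ and $G'=(I-\Pi)G$. For two matrices let
$$[M,N]=\tr M\,\tr N-\tr(MN),$$
and define
$$\ell=[\Pi G,G],\qquad L=1+\tr G+\ell .$$
Since $\Pi G$ has rank at most one, $\ell=[\Pi G,G']$, and so $|\ell|\le4|\Pi G|\,|G'|$. The function $L$ agrees with $D$ to first order in $G$. Treating the cases $|G|\le1$ and $|G|>1$ separately, we find that $|L-D|\le C(|G|^2+(D-1)^2)$. Hence, by Proposition \ref{centre},
\begin{equation}\label{LD0}
\int_{\Omega_{r_1}}|L-D|\,dx\le C\delta .
\end{equation}

\smallskip\noindent{\it Step 1: $L$ can replace $D$ in weighted integrals.}
We show that for every bounded Borel $\zeta\ge0$ with compact support in $[0,\infty)$,
\begin{equation}\label{LD}
\Big|\int\zeta\,(L-D)\,dx\Big|\le C\int\widehat\zeta\,|G|^2\,dx+C\Big(\widehat\zeta(0)+\sup_{[0,r_1)}\zeta\Big)\delta .
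\end{equation}
Let $g$ be Lipschitz with compact support in $[0,\infty)$, and let $\Xi=g(\varrho)\,y$, so that $\nabla\Xi=gF+\varrho g'\,\Pi F$. We have $\int\tr\nabla\Xi=0$. We also have $\int[\nabla\Xi,\nabla Y]=0$ for all $Y\in H^1(\R^3,\R^3)$, by integration by parts and density. Take for $Y$ a truncation of $y$ at a radius beyond the support of $g$. Since $[\nabla\Xi,I]=2\tr\nabla\Xi$, we obtain $\int[\nabla\Xi,G]=0$. Now
$$\tr(\Pi F)+[\Pi F,G]=L,\qquad \tr F+[F,G]=3L-3\ell+[G,G].$$
Therefore the identity $\int\tr\nabla\Xi+[\nabla\Xi,G]=0$, and (\ref{deg}), give
\begin{equation}\label{null}
\int(3g+\varrho g')\,L\,dx=\int g\,\big(3\ell-[G,G]\big)\,dx,\qquad \int(3g+\varrho g')\,D\,dx=0 .
\end{equation}
The values of $g'$ on a null set play no role, because $L$ and $D$ vanish where $\nabla\varrho=0$. Choose
$$g(r)=-\bar r^{-3}\int_{\bar r}^\infty\zeta(s)\,s^2\,ds,\qquad \bar r=\max(r,r_1).$$
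Then $|g|\le C\widehat\zeta$, and $3g+rg'$ equals $\zeta$ on $[r_1,\infty)$ and $3g(0)$ on $[0,r_1)$. So (\ref{LD}) follows from (\ref{null}) and (\ref{LD0}).

\smallskip\noindent{\it Step 2: $n$ is close to the normal of the level sets.}
Let $k(r)=\int_r^\infty\omega(s)\,ds/s$. Then $k\le C\widehat\omega$ and $\widehat k\le\widehat\omega/3$. The identity $\int\tr\nabla\Xi=0$ for $g=k$ reads
$$\int\omega\,n\cdot\nabla\varrho\,dx=\int k\,\tr F\,dx=\int k\,(2+D)\,dx+\int k\,(L-D-\ell)\,dx .$$
By Fubini's theorem and (\ref{deg}),
$$\int k\,(2+D)\,dx=\int\omega\,(4\pi R^2+\chi)\,dr,\qquad \int\omega\,\alpha\,dx=\int\omega\,(4\pi R^2+\iota)\,dr .$$
Using $\chi\ge0$ and (\ref{LD}) with $\zeta=k$, we conclude that
\begin{equation}\label{tilt}
\int\omega\,(\alpha-n\cdot\nabla\varrho)\,dx\le\int\omega\,\iota\,dr+C\int\widehat\omega\,|G|^2\,dx+C\,\widehat\omega(0)\,\delta .
\end{equation}

\smallskip\noindent{\it Step 3: conclusion.}
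Expanding the squares gives
\begin{align*}
|\Pi G|^2&=(\alpha-1)^2+2(\alpha-n\cdot\nabla\varrho),\\
|G'|^2&=T-2(\alpha-n\cdot\nabla\varrho)+2\ell-2(L-D).
\end{align*}
Since $\alpha\ge n\cdot\nabla\varrho$ and $2\ell\le\frac12|G'|^2+32|\Pi G|^2$, it follows that
$$|G|^2\le2T-4(L-D)+65(\alpha-1)^2+130(\alpha-n\cdot\nabla\varrho).$$
Multiply by $\omega$, integrate, and use (\ref{tilt}) and (\ref{LD}) with $\zeta=\omega$.\finprf

\noindent{\bf Proof of Theorem \ref{T1}.}
We first prove (\ref{stab}). Define
$$\Delta=\int S\,dx+\int_{\Omega_{r_*}}\eps^2b^2|T|\,dx+\int\tau\,\iota\,dr .$$
By (\ref{all}) and $h(\varrho)\asymp|\phi-P|$, each of $S$, $\tau\alpha$ and $p$ is bounded by $Cw$. So $\Delta$ is finite, and so is
\begin{equation}\label{pint}
\int p\,dx=\int\frac{2\tau}r\,|\Omega_r|\,dr .
\end{equation}
On $\Omega_{r_*}$ we have $a\ge c$, so (\ref{TQ}) gives $\eps^2b^2T\ge-\eps a^{-2}S\ge-C\eps S$. As $\kappa\le\lambda_0^{-1/2}<1$, for $\eps$ small
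$$(1-\kappa)S+\eps^2b^2T\ge cS+\eps^2b^2|T|\qquad\mbox{on }\Omega_{r_*}.$$
The equality case of (\ref{cal}) shows that $E(\phi_h)=\int4\pi r^2(\tau+\mu-p)\,dr$. Moreover, by (\ref{deg}) and (\ref{pint}),
$$\int(\tau\alpha-p)\,dx-\int4\pi r^2(\tau-p)\,dr=\int\tau\,(\iota-\chi)\,dr .$$
Integrate (\ref{cal}) over $\Omega_\rho$, use (\ref{deg}) for the term $\mu D$, and let $\rho\to\infty$. With $\omega_\rho=\eps^2b^2\,\un_{[r_*,\rho)}$ we find
\begin{equation}\label{main}
E(\phi)-E(\phi_h)\ge c\,\Delta-\int\tau\chi\,dr+\liminf_{\rho\to\infty}\int\omega_\rho\,T\,dx .
\end{equation}
The second term on the right is controlled by the following lemma.

\begin{lemma}\label{radial}
For $\eps$ small, $\ \int\tau\chi\,dr\le C\eps\Delta$.
\end{lemma}

\noindent{\bf Proof.}
We have $q^2\asymp(R-r)^2(R+r)$, so $\chi+(R-r)^2\le Cq^2/r$. It is therefore enough to estimate $H=\int\tau q^2\,dr/r$, which is finite by (\ref{pint}).

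Let $r>r_*$ and $U=\Omega_r\setminus\Omega_{r_*}$. By the triangle inequality in $\R^2$,
$$q(r)\le q(r_*)+\Big|\,\|1\|_{L^2(U)}-\|\sqrt{4\pi}\,s\|_{L^2(r_*,r)}\Big| .$$
By (\ref{deg}), $\|\sqrt\alpha\|_{L^2(U)}=\|\Per(\Omega_s)^{1/2}\|_{L^2(r_*,r)}$. Moreover
$$|\sqrt\alpha-1|\le|\alpha-1|,\qquad \big|\Per(\Omega_s)^{1/2}-\sqrt{4\pi}\,s\big|\le\sqrt{\iota(s)}+\sqrt{4\pi}\,|R(s)-s| .$$
By (\ref{core}) and (\ref{tail}), $S\ge ch^2(D-1)^2$ on $\Omega_{r_*}$ and $S\ge ch^2(\alpha-1)^2$ on $U$. Together with (\ref{vol}), these facts give, for all $r>0$,
$$q(r)^2\le C\int_{\Omega_r}\frac S{h^2}\,dx+C\int_{r_*}^{\max(r,r_*)}\Big(\iota+\frac{q^2}s\Big)\,ds .$$
Multiply by $2\tau/r=-p'$ and integrate:
$$H\le C\int\frac p{h^2}\,S\,dx+C\int_{r_*}^\infty p\,\Big(\iota+\frac{q^2}s\Big)\,ds .$$
Now $p\le C\eps h^2$ everywhere, and $h^2\le C\tau$ on $[r_*,\infty)$. Hence $H\le C\eps(\Delta+H)$, and the lemma follows.\finprf

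It remains to estimate the last term of (\ref{main}). Let $O$ be given by Proposition \ref{centre}, and put $Z(r)=\int_{\Omega_r}|F-O|^2\,dx$. By (\ref{core}), and since $h\ge\sqrt\eps$ on $[0,r_*]$,
$$\delta+\int_{r_1}^{r_*}\iota\,dr\le C\eps^{-3}\Delta .$$
Apply Proposition \ref{korn} with $\omega=\un_{[r_1,r)}$, where $r_1<r\le r_*$. Then $\widehat\omega(s)\le C(r-s)_+$. Together with Proposition \ref{centre} this gives
$$Z(r)\le C\eps^{-3}\Delta+C\int_0^rZ(s)\,ds\qquad\mbox{for }0<r\le r_* .$$
By Gronwall's lemma,
\begin{equation}\label{Z}
Z(r_*)\le C\eps^{-3}\Delta .
\end{equation}

Next apply Proposition \ref{korn} with $\omega=\omega_\rho$. By (\ref{all}) and (\ref{tail}),
$$\widehat\omega_\rho\le C\eps\,\omega_\rho\ \mbox{ on }[r_*,\infty),\qquad \widehat\omega_\rho\le C\eps^4\ \mbox{ on }[0,r_*),$$
$$\omega_\rho\,(\alpha-1)^2\le C\eps^2S,\qquad \omega_\rho\le C\eps^2\tau .$$
Therefore
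$$(1-C\eps)\int\omega_\rho|F-O|^2\,dx\le2\int\omega_\rho\,T\,dx+C\eps^2\Delta+C\eps^4\big(Z(r_*)+\delta\big).$$
For $\eps$ small, (\ref{Z}) now yields
$$\int\omega_\rho\,T\,dx\ge\frac14\int\omega_\rho|F-O|^2\,dx-C\eps\Delta .$$
Insert this and Lemma \ref{radial} in (\ref{main}):
$$E(\phi)-E(\phi_h)\ge(c-C\eps)\,\Delta+\frac{\eps^2}4\int_{\Omega\setminus\Omega_{r_*}}b^2\,|F-O|^2\,dx .$$
Since $b\le C$, this inequality and (\ref{Z}) prove (\ref{stab}) for $\eps\le\eps_0(\lambda_0)$. We take $M=\eps_0^{-6}$.

In particular $\phi_h$ is a minimizer, and so are its compositions with orientation preserving rigid motions. Conversely, let $\phi$ be a minimizer of degree one. By (\ref{stab}) there is $O\in SO(3)$ with $F=O$ a.e. in $\Omega$. By (\ref{all}),
$$|\nabla\phi|\le C\eps^{-1}|\phi-P|\qquad\mbox{a.e. in }\R^3 .$$
So $\phi$ is Lipschitz, and the functions $\log(|\phi-P|+s)$ are Lipschitz uniformly in $s>0$. As $\phi$ is not constant, it never takes the value $P$. Hence $y$ is locally Lipschitz on $\R^3$ with gradient $O$, and $\phi(x)=\phi_h(O(x-x_0))$ for some $x_0$.

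The degree $-1$ is reduced to the degree $1$ by $x\mapsto-x$. In the original units the profile is $f(r)=h\big((m^2/\lambda)^{1/6}r\big)$.\finprf

\noindent{\bf Proof of Corollary \ref{cor}.}
The diffeomorphism $\phi_h$ is a $C^1$ weak solution of the Euler--Lagrange system of $E$. In analytic charts of $S^3$ the integrand is analytic. It satisfies the strict Legendre--Hadamard condition, because $\eps>0$ and minors are affine along lines of rank one. By the classical regularity theory for $C^1$ extremals \cite{Mo}, $\phi_h$ is analytic.

Let $\psi$ be smooth, with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. The hedgehogs with profiles $h(r)\psi(r/\rho)$ are smooth, have degree one and equal $P$ outside a ball. Their energies tend to $E(\phi_h)$ as $\rho\to\infty$, since $h$ and $h'$ decay exponentially.\finprf

\end{document}
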